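\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\e{\epsilon}
\def\pa{\partial}
\def\nb{\nabla}
\def\om{\omega}
\def\ddb{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Partial $C^0$ estimate and scalar curvature]{Partial $C^0$ estimate under a scalar curvature lower bound and convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a partial $C^0$ estimate, in terms of adjoint bundles, for polarized K\"ahler manifolds. Its constants depend only on the dimension, a lower bound for the scalar curvature and a Sobolev constant. No bound on the Ricci curvature is assumed. Under the same hypotheses the K\"ahler Ricci flow satisfies $|R|\le C/t$ for a definite time. We deduce a theorem of Donaldson-Sun type: if the volumes are bounded, a sequence of such manifolds subconverges in a Hilbert scheme to a normal variety with log terminal singularities, and the Gromov-Hausdorff limit is a continuous image of this variety. Constant scalar curvature metrics converge smoothly on a Zariski open subset of it.
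\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns polarized K\"ahler manifolds $(M,L,\om)$. Here $M$ is compact and connected, of complex dimension $n\ge2$, and $\om\in2\pi c_1(L)$ is the curvature of a Hermitian metric on the holomorphic line bundle $L$. We write $K$ for the canonical bundle, $\Ric$ for the Ricci form, $R=\tr_\om\Ric$ and $dV=\om^n/n!$. Our standing assumption is that, for some $\Lambda\ge1$ and all $u\in C^\infty(M)$,
\begin{equation}\label{hyp}
R\ge-\Lambda,\qquad
\Big(\int_M|u|^{\frac{2n}{n-1}}dV\Big)^{\frac{n-1}{n}}\le\Lambda\int_M\big(|\nb u|^2+(1+|R|)u^2\big)dV .
\end{equation}
The second condition is implied by the usual Sobolev inequality. Given the first one, it amounts to a lower bound for Perelman's entropy.

Tian's partial $C^0$ estimate \cite{Ti1} is a uniform lower bound for the Bergman kernel of a fixed power of $L$. It says that $\om$ is a Fubini-Study metric up to a bounded potential, and so it connects metric limits with algebraic limits. Donaldson and Sun \cite{DS} proved it for non-collapsed manifolds with bounded Ricci curvature, and showed that the limits are normal projective varieties. Liu and Sz\'ekelyhidi \cite{LS} removed the upper Ricci bound.

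Along the K\"ahler Ricci flow on a Fano manifold the estimate is closely tied to the Hamilton-Tian conjecture \cite{Ti2}; see \cite{TZz, CW, Ba0, Zk, WZ}. In the recent proof of that conjecture in \cite{TZZZZ}, which was our starting point, each time slice is replaced by a conformal metric satisfying an integral Laplace comparison. That argument rests on Perelman's bounds for the Ricci potential \cite{ST}, which are special to the class $2\pi c_1(M)$.

For other classes the natural objects are constant scalar curvature K\"ahler (cscK) and extremal metrics. Tian and Viaclovsky \cite{TV} conjectured that the singular set of a non-collapsed limit of extremal metrics is a holomorphic subvariety of real codimension at least $4$. Behind the algebraic part of their conjecture lies the following question.

\medskip
{\it Do the partial $C^0$ estimate and the algebraicity of limits survive when the bound on the Ricci curvature is replaced by a bound on the scalar curvature?}
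\medskip

For surfaces, or under an $L^n$ bound on the curvature tensor, one has orbifold compactness \cite{TV, CWe}. Starting from it, J. Zhang and K. Zhou \cite{ZZ} recently treated polarized cscK surfaces. Here we answer the question in every dimension, in the form stated below. Most of the answer needs only the lower bound in \eqref{hyp}.

Our tool is the K\"ahler Ricci flow (KRF)
\begin{equation}\label{krf}
\pa_s\om(s)=-\Ric(\om(s)),\qquad\om(0)=\om .
\end{equation}
We write $\om(s)=\om-s\Ric(\om)+\ddb\varphi(s)$, where $\dot\varphi=\log(\om(s)^n/\om^n)$ and $\varphi(0)=0$. Then $\ddot\varphi=-R$, so
\begin{equation}\label{defq}
q(t):=\varphi(t)-t\dot\varphi(t)=\int_0^tsR\,ds .
\end{equation}
Let $\Delta=g^{j\bar k}\pa_j\pa_{\bar k}$ and $\Box=\pa_s-\Delta$, and let $d_s$, $dV_s$ be the distance and volume element of $\om(s)$. For $s<t$ let $d\nu_{x,t;s}=p(x,t;\cdot,s)dV_s$ be the conjugate heat kernel measure. We write $\nu_s$ when the base point $(x,t)$ is understood. Thus $\frac{d}{ds}\int u\,d\nu_s=\int\Box u\,d\nu_s$.

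\medskip
\noindent{\it Basic Properties KRF.} Assume \eqref{hyp} and let $T=\min\{1/(n+2),1/\Lambda\}$. The following hold with $C=C(n,\Lambda)$.

1. The flow exists on $[0,T]$. There $R\ge-\Lambda$, and the Sobolev inequality in \eqref{hyp} holds with constant $C$.

2. For $0<\tau\le t$ and the base point $(x,t)$,
\begin{gather*}
\int_0^t\!\!\int|\Ric|^2d\nu_sds\le R(x,t)+\Lambda,\qquad
\int_0^{t-\tau}\!\!\int|\Ric|^2d\nu_sds\le\frac n\tau+\Lambda,\\
\int_{t-\tau}^t(t-s)^2\!\int|\Ric|^2d\nu_sds\le C(n)\tau .
\end{gather*}

3. For each $(x,t)$ and $s<t$ there is a point $z$, called a center of $(x,t)$ at time $s$, such that
\[
\int d_s^2(z,\cdot)\,d\nu_s\le C(t-s),\qquad
p(x,t;y,s)\le\frac{C}{(t-s)^n}\exp\Big(-\frac{d_s^2(z,y)}{C(t-s)}\Big).
\]

4. Let $\Box u=0$ for $s\ge s_0$. Then $\sup|\pa u|$ is non-increasing in $s$, and $(s-s_0)|\pa u|^2\le\sup u^2(\cdot,s_0)$. If $t-\tau\ge s_0$ and $\tau'\le\tau/11$, then
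\[
\Vert u\Vert_{L^{12}(\nu_{t-\tau'})}\le\Vert u\Vert_{L^2(\nu_{t-\tau})}.
\]

5. Let $(M_i,\om_i(s),x_i)$, $s\in[-1,0]$, be obtained from such flows by scaling up and translating time. Along a subsequence there are integers $j_i\to\infty$, growing as slowly as we wish, with the following property. The flows rescaled by $j_i$, with the measures $\nu_{x_i,0;s}$, converge smoothly on compact sets to a K\"ahler Ricci flow spacetime $\mathcal R$ over $s=-\tau\in(-\infty,0)$, the regular part of a shrinking soliton. The slices $\mathcal R_s$ are connected. The limit measures $d\nu_s=(2\pi\tau)^{-n}e^{-f}dV_s$ have mass $1$, and for a constant $W$,
\begin{equation}\label{sol}
\Ric+\ddb f=\om/\tau,\qquad\pa_sf=|\pa f|^2,\qquad\tau(|\pa f|^2+R)=f-W .
\end{equation}
There is an identification $\mathcal R=\mathcal R_{-1}\times(-\infty,0)$ in which $(y,s)\mapsto(y,ms)$ preserves $f$ and realizes the parabolic rescaling by $m$. There are functions $0\le\chi\le1$ with compact support in $\mathcal R_{-1}$ for which $\int(1-\chi+|\pa\chi|^2)d\nu_{-1}$ is arbitrarily small.

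\medskip
In Property 1, $K+(n+1)L$ is nef by Mori's cone theorem, so the existence time follows from \cite{TZo}. The Sobolev inequality is due to Q. S. Zhang \cite{Zq} and Ye \cite{Ye}, and is based on Perelman's entropy \cite{P}. For Property 2, note that $r(s)=\int R\,d\nu_s$ satisfies $r'=\int|\Ric|^2d\nu_s\ge r^2/n$. Hence $r(s)\le n/(t-s)$, and the last inequality follows by a dyadic sum. Properties 3 and 4 are the maximum principle and Proposition 3.12 and Theorems 7.2, 12.1 of \cite{Ba1}. Property 5 is Bamler's description of a tangent flow at the base point of a non-collapsed limit; see \cite{Ba2} and Theorems 2.3--2.6, Addendum 2.7 and Theorem 2.18 of \cite{Ba3}. The cut-off functions exist because the singular set has codimension $4$ (Lemma 15.27 of \cite{Ba3} and self-similarity).

Given integers $N$ and $k$, equip $N(K+kL)$ with the Hermitian metric induced by $\om$ and the metric of $L$. Let $B_k=\sum|\sigma_l|^2$ be its Bergman kernel, where $\{\sigma_l\}$ is an $L^2(dV)$ orthonormal basis of holomorphic sections. Let $\gamma_k$ be the pull-back of the Fubini-Study form by this basis. Our main estimate is the following.

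\begin{theorem}\label{thmain}
There are integers $N,k_0$ and constants $t_0,C>0$, depending only on $n$ and $\Lambda$, such that the following hold for every $(M,L,\om)$ satisfying \eqref{hyp} and every $k\ge k_0$.

(a). $B_k>0$ and $C^{-1}\le B_{2k}/B_k\le C$ on $M$. In other words,
\[
Nk\,\om=\gamma_{2k}-\gamma_k+\ddb\phi_k,\qquad|\phi_k|\le\log C .
\]

(b). The flow \eqref{krf} satisfies $-\Lambda\le R(\cdot,t)\le C/t$ for $0<t\le t_0$.

(c). $\big|\log(k^{-n}B_k)-Nk\,\varphi(\cdot,1/k)\big|\le C$ on $M$.
\end{theorem}

No bound on the volume or the diameter is required. One consequence is that $\om$ has a non-collapsed K\"ahler companion with Ricci curvature bounded below, on which the classical Laplace and volume comparisons hold. It solves the continuity equation of La Nave and Tian \cite{LT}, and it will play the role that the conformal metric plays in \cite{TZZZZ}.

\begin{corollary}\label{cocomp}
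For $0<t\le t_0$ there is a K\"ahler metric $\hat\om=\om(t)+\ddb\psi$ with $\hat\om=\om-t\Ric(\hat\om)$. It satisfies
\[
\Ric(\hat\om)>-\hat\om/t,\qquad|\psi|\le Ct,\qquad\Vol_{\hat\om}B_{\hat\om}(x,\sqrt t)\ge C^{-1}t^n\quad\text{for all }x\in M,
\]
where $C=C(n,\Lambda)$.
\end{corollary}

\begin{remark}
One cannot bound $B_k$ itself from below. Take a product with a curve on which a cone point of angle less than $2\pi$ has been smoothed. Then \eqref{hyp} holds uniformly, while $B_k\to0$ at the cone point as the smoothing is removed. This factor cancels in the quotient in (a).
\end{remark}

The second theorem describes the limits.

\begin{theorem}\label{thconv}
Let $(M_i,L_i,\om_i)$ satisfy \eqref{hyp} and $\Vol(M_i)\le V$. After passing to a subsequence, the following hold.

(a). There are embeddings $\Phi_i:M_i\to\mathbb{CP}^D$, given by a fixed multiple of $K_{M_i}+k_0L_i$, whose images converge in the Hilbert scheme to a normal projective variety $X$. The singularities of $X$ are log terminal, and $NK_X$ is Cartier.

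(b). The forms $\om_i$ converge to a closed positive current $\om_\infty$ on $X$ with continuous local potentials, in the sense that local potentials converge uniformly.

(c). The spaces $(M_i,\om_i)$ converge in the Gromov-Hausdorff sense to a compact space $Z$, and the maps $\Phi_i^{-1}$ converge to a continuous surjection $\pi:X\to Z$. For each $k\ge k_0$, the Gromov-Hausdorff limit of $(M_i,\om_i(1/k))$ is homeomorphic to $X$.

(d). Suppose also that $R(\om_i)\le\Lambda$. Then there is a nonempty Zariski open set $U\subset X_{reg}$ on which $\om_\infty$ is a K\"ahler metric and $\om_i\to\om_\infty$ in $C^{1,\alpha}_{loc}$. The map $\pi$ is a locally isometric homeomorphism from $U$ onto an open dense subset of $Z$. If the $\om_i$ are cscK, the convergence on $U$ is smooth.
\end{theorem}

So the singular set of a non-collapsed limit of polarized cscK manifolds lies in the image of a proper subvariety of a log terminal flat limit, and the regular set is connected. When $K$ is a multiple of $L$ we also get the partial $C^0$ estimate in its original form.

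\begin{corollary}\label{coprop}
Assume \eqref{hyp}, $\Vol(M)\le V$ and $K\cong\lambda L$ for an integer $\lambda$. Then the Bergman kernel of $N(k_0+\lambda)L$ with respect to $\om$ is at least $c(n,\Lambda,V)>0$.
\end{corollary}

This covers Fano, Calabi-Yau and canonically polarized manifolds. The time slices of a normalized KRF on a Fano manifold satisfy \eqref{hyp} uniformly \cite{Zq, Ye}. Hence the partial $C^0$ estimate along that flow, and Perelman's bound on its scalar curvature, are special cases.

Here is an outline of the proof. Each bundle $aL+bK$ carries a time dependent metric for which $\log|\sigma|^2$ solves the heat equation whenever $\sigma$ is holomorphic. The Ricci curvature enters the curvature of this metric with the coefficient $b-as$. This vanishes at $t=b/a$, so at that time Property 2 gives a gradient estimate, and one can construct peak sections. The key point is that such a section still does not vanish at slightly later times, when the coefficient is small but not zero. We prove this by a three annulus inequality whose constants depend only on $n$. At those times $\log|\sigma|^2$ is a local Ricci potential, and an argument in the style of Perelman bounds the scalar curvature.

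Several ideas come from earlier work. The construction of peak sections, including the treatment of holonomy, follows \cite{DS}. H\"ormander's method was brought to Bamler's limit spaces by Hallgren \cite{Ha}, Jian-Song-Tian \cite{JST} and Hallgren-Zhang \cite{HZ}. The flow was used to regularize Fano metrics with a lower Ricci bound by Jiang \cite{Ji} and Chen-Wang \cite{CW}. That $K+kL$ corresponds to flowing for time $1/k$ goes back to Berman \cite{Be}. Jian and Song \cite{JS} recently proved a Type I bound for $R$ at the singular time of a KRF. Theorem \ref{thmain} (b) concerns the initial time, and its proof does not use their result.

Section 2 contains the proof of Theorem \ref{thmain}, and Section 3 that of Theorem \ref{thconv}. The letters $C,c$ denote positive constants which may vary. In Section 2 they depend only on $n$ and $\Lambda$ unless stated otherwise. We write $A\approx B$ for $cA\le B\le CA$.

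\section{Proof of Theorem \ref{thmain}, partial $C^0$ estimate}

There are five steps.
\medskip

{\it Step 1.} Holomorphic sections along the flow.

Let $a,b$ be integers and let $\sigma\ne0$ be a holomorphic section of $aL+bK$. Let $|\sigma|_0$ be its norm with respect to $\om$ and the metric of $L$. Define
\begin{equation}\label{norm}
|\sigma|_s^2=|\sigma|_0^2\exp\big(-a\varphi-(b-as)\dot\varphi-nas\big)=|\sigma|_0^2\exp\big(-aq-b\dot\varphi-nas\big).
\end{equation}
These norms are multiplicative under tensor products. The curvature of $|\cdot|_s$ is
\begin{equation}\label{eta}
\eta=a\,\om(s)-(b-as)\Ric(\om(s)).
\end{equation}
Throughout this section we put
\[
v=|\sigma|_s^2,\qquad w=\log v,\qquad G=|\nb\sigma|_s^2=e^w|\pa w|^2 .
\]
Away from the zeros of $\sigma$ we have $\ddb w=-\eta$ and $\pa_sw=(b-as)R-na=-\tr\eta$. Therefore
\begin{equation}\label{heat}
\Box w=0,\qquad\Box v=-G .
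\end{equation}
By the maximum principle, $v$ and $v^{1/2}$ lie below the solutions of the heat equation with the same initial data. A parabolic rescaling of the flow by a factor $m$ leaves $v$ and $\eta$ unchanged, and replaces $a$ by $a/m$ in \eqref{eta}.

Along the KRF, \eqref{heat} gives $\Box|\pa w|^2=-|w_{jk}|^2-|\eta|^2$. Let $\xi=\xi(w)$ be a smooth function and set $S_{jk}=w_{jk}+\xi'w_jw_k$. Expanding and completing the square, we obtain in a unitary frame
\begin{equation}\label{boch}
\begin{aligned}
\Box\big(e^\xi|\pa w|^2\big)&=e^\xi\big(-|S|^2-|\eta|^2+2\xi'\eta_{j\bar k}w_{\bar j}w_k-\xi''|\pa w|^4\big),\\
\pa_j\big(e^\xi|\pa w|^2\big)&=e^\xi\big(S_{jk}w_{\bar k}-\eta_{j\bar k}w_k\big).
\end{aligned}
\end{equation}
Take $\xi=w+\log(1+e^w)$, so that $1\le\xi'\le2$ and $\xi''=v/(1+v)^2$. Then $H=e^\xi|\pa w|^2=(1+v)G$ is smooth on all of $M$, and $|\pa H|^2\le2He^\xi(|S|^2+|\eta|^2)$. Hence
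\begin{equation}\label{boxH}
\Box H\le-\frac{|\pa H|^2}{2(1+H)}+4|\eta|H-\frac{H^2}{(1+v)^3}.
\end{equation}
By continuity this also holds at the zeros of $\sigma$.

\begin{lemma}\label{legrad}
Suppose $v\le A$ on $M\times[t-\tau,t]$, and fix a base point $(x,t)$. Then for $s\in[t-\tau/2,t]$,
\begin{equation}\label{grad}
\int G\,d\nu_s\le C(A)\Big(\frac1\tau+\int_{t-\tau}^t\!\int|\eta|^2d\nu_{s'}ds'\Big).
\end{equation}
For $s=t$ the left side is $G(x,t)$. If $a>0$, $t=b/a$ and $a\tau\le1$, then the right side is at most $C(n,A)/\tau$.
\end{lemma}

\begin{proof}
By \eqref{boxH}, $\Box H\le C(A)|\eta|^2$. By \eqref{heat} there is a time in $[t-\tau,t-\tau/2]$ at which $\int G\,d\nu\le2A/\tau$. Integrating from that time gives \eqref{grad}. If $t=b/a$, then $|\eta|\le a\sqrt n+a(t-s)|\Ric|$, and the last claim follows from Property 2.
\end{proof}

{\it Step 2.} Peak sections.

\begin{proposition}\label{prpeak}
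There are an integer $N\ge2$ and a constant $C_0\ge1$, depending only on $n$ and $\Lambda$, with the following property. Let $a,b$ be positive integers with $t=b/a\le T$, and let $x\in M$. Then $N(aL+bK)$ has a holomorphic section $\sigma$ such that $|\sigma|_t(x)=1$ and
\[
\sup_M|\sigma|_s^2\le C_0,\qquad\int_M|\sigma|_s^2dV_s\le C_0a^{-n}\qquad\text{for }s\in[t-1/a,T].
\]
\end{proposition}

\begin{proof}
We claim that there is $m_0=m_0(n,\Lambda)$ such that, for some $m\le m_0$, the bundle $m(aL+bK)$ has a section with
\begin{equation}\label{claim}
v(x,t)\ge\tfrac12,\qquad\int_Mv\,dV_s\le m_0(ma)^{-n}\quad\text{at }s=t-\frac1{ma}.
\end{equation}

Assume this for the moment. By Property 3 and the maximum principle, $v\le C$ for $s\ge t-1/(2ma)$. Also
\[
\pa_sw=ma\big((t-s)R-n\big),\qquad\pa_s\log(v\,dV_s)=\big(ma(t-s)-1\big)R-nma .
\]
The first expression is at least $-Ca$ for $s\le t$, and the second is at least $-Ca$ for $s\le t-1/(ma)$. So $v\le C$ for all $s\ge t-1/a$, and $\int v\,dV_s\le Ca^{-n}$ at $s=t-1/a$. The integral bound persists, since $\frac d{ds}\int v\,dV_s\le\Lambda\int v\,dV_s$. Thus a constant multiple of $\sigma^{N/m}$, with $N=2\cdot m_0!$, is as required.

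Suppose the claim fails with $m_0=i$ for data $(M_i,L_i,\om_i,a_i,b_i,x_i)$. Translate $t$ to $0$ and rescale by $j_ia_i$, where $j_i\le\sqrt i$ is given by Property 5. The flows converge on $\mathcal R$. Put $E_i=j_i(a_iL_i+b_iK)$ and $\tau=-s$. The metric $|\cdot|_s$ on $E_i$ has curvature $\om-\tau\Ric$, and $\pa_s\log|\cdot|_s^2=\tau R-n$. Write $d\nu_{x_i,0;s}=(2\pi\tau)^{-n}e^{-f_i}dV_s$ and define a second metric on $E_i$ by
\begin{equation}\label{flat}
\Vert\cdot\Vert^2=e^{\tau(f_i-W-n)}|\cdot|_s^2 .
\end{equation}
By \eqref{sol}, both the curvature of $\Vert\cdot\Vert$ and $\pa_s\log\Vert\cdot\Vert^2$ tend to $0$ in $C^\infty_{loc}(\mathcal R)$. So the induced unitary connections over spacetime become flat. Along a subsequence their holonomies converge to a character $\varrho$ of the countable group $H_1(\mathcal R,\mathbb Z)$.

We can arrange that $\varrho$ is trivial. Indeed, the character group is compact, so $\varrho^{m_l}\to1$ for some positive integers $m_l$. Replacing $j_i$ by $mj_i$ rescales the flow by $m$, and replaces $(E_i,\Vert\cdot\Vert)$ by its $m$-th power. By self-similarity the limit $\mathcal R$ is unchanged, and $\varrho$ becomes $\varrho^m$. We take $m=m_{l(i)}\le\sqrt i$ with $l(i)\to\infty$ slowly enough, and rename $mj_i$ as $j_i$. Now $j_i\le i$.

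At time $-1$ there are then smooth sections $e_i$ of $E_i$, defined on domains exhausting $\mathcal R_{-1}$, with $\Vert e_i\Vert=1$ and $\sup\Vert\nb e_i\Vert\to0$. Choose cut-off functions $\chi_i$ from Property 5, slowly enough. At this time $|\cdot|^2dV$ is a fixed multiple of $\Vert\cdot\Vert^2d\nu$. Hence
\[
\int|\chi_ie_i|^2dV\le C,\qquad\int|\bar\pa(\chi_ie_i)|^2dV\to0 .
\]
Here and in the rest of this proof $C$ is independent of $i$. At time $-1$ the bundle $E_i-K$ has curvature exactly $\om$. By H\"ormander's estimate for $(n,1)$-forms on $M_i$, there are holomorphic sections $\sigma_i$ of $E_i$ with $\int|\sigma_i-\chi_ie_i|^2dV\to0$. In particular $\int v_i\,dV_{-1}\le C$, and Property 3 gives
\begin{equation}\label{supv}
v_i\le C(1+s)^{-n}\qquad\text{on }M_i\times(-1,0].
\end{equation}

Next we show that $\Vert\sigma_i\Vert\to1$ on $\mathcal R_s$ for every $s\in[-1,0)$. On a small parabolic neighborhood in $\mathcal R$ we can write $\Vert\sigma_i\Vert=(1+o(1))|g_i|$, where $g_i$ is holomorphic and independent of time. The $g_i$ are locally bounded, by \eqref{supv} and the $L^2$ bound at time $-1$. So a subsequence of $\Vert\sigma_i\Vert$ converges locally uniformly on $\mathcal R\cap\{s\ge-1\}$, and the limit is locally the modulus of a time independent holomorphic function. The set of times at which this limit is identically $1$ contains $-1$ and is closed. It is also open, by unique continuation on the connected slices. This proves the assertion.

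By Fatou's lemma and self-similarity, for $0<\tau<1$,
\[
\liminf_{i\to\infty}\int v_i\,d\nu_{x_i,0;-\tau}\ge\int_{\mathcal R_{-1}}e^{-\tau(f-W-n)}d\nu_{-1}.
\]
The right side exceeds $3/4$ for small $\tau$, again by Fatou's lemma. By \eqref{supv} and Lemma \ref{legrad}, $\int G_i\,d\nu_s\le C$ for $s\in[-1/4,0]$. Therefore
\[
v_i(x_i,0)=\int v_i\,d\nu_{-\tau}-\int_{-\tau}^0\!\int G_i\,d\nu_sds\ge\frac34-C\tau\ge\frac12
\]
for a small fixed $\tau$ and all large $i$. So \eqref{claim} holds with $m=j_i$ and $m_0=i$, a contradiction.
\end{proof}

{\it Step 3.} A three annulus inequality.

At base times other than $b/a$, we have no a priori bound for the right side of \eqref{grad}. The next lemma is the substitute. It is homogeneous in $\sigma$, so it can be iterated over all scales.

\begin{lemma}\label{legap}
Fix a base point $(y,t)$ and put $I(\tau)=\int v\,d\nu_{t-\tau}$, which is non-decreasing in $\tau$. Let $0<\theta\le1/22$. Suppose $\tau\le t$, $|a|\tau\le1$ and $|b-at|\le\theta$. Then
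\[
I(\theta\tau)-I(\theta^2\tau)\le C_1\theta^{1/3}I(\tau),\qquad C_1=C_1(n).
\]
\end{lemma}

\begin{proof}
Rescale so that $\tau=1$. Then $|a|\le1$ and $R\ge-1$. Normalize $\sigma$ so that $I(1)=1$. In this proof constants depend only on $n$, and $\iint_{[\alpha,\beta]}$ denotes integration against $d\nu_sds$ over $t-s\in[\alpha,\beta]$.

Property 4, applied to the solution of the heat equation starting from $v^{1/2}$, gives
\begin{equation}\label{v6}
\int v^6d\nu_s\le1\qquad\text{for }t-s\le1/11 .
\end{equation}
Since $|\eta|\le\sqrt n+(\theta+t-s)|\Ric|$, Property 2 gives
\begin{equation}\label{eta2}
\iint_{[\theta^2,1]}|\eta|^2\le C+C\theta^2\big(n\theta^{-2}+1\big)\le C .
\end{equation}

Let $J=(1+H)^{1/2}$. We have $\Box J=\Box H/(2J)+|\pa H|^2/(4J^3)$ and $H^2/J\ge J^3/2-2$. So \eqref{boxH} and Young's inequality imply
\begin{equation}\label{boxJ}
\begin{aligned}
\Box J&\le2|\eta|J-\frac{J^3}{4(1+v)^3}+1\\
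&\le-\frac{J^3}{8(1+v)^3}+C|\eta|^{3/2}(1+v)^{3/2}+1 .
\end{aligned}
\end{equation}
By H\"older's inequality with exponents $4/3$ and $4$, together with \eqref{v6} and \eqref{eta2},
\[
\iint_{[\theta^2,1/11]}|\eta|^{3/2}(1+v)^{3/2}\le C .
\]
Since $\iint_{[0,1]}G\le1$, there is a time with $t-s\in[1/22,1/11]$ at which $\int G\,d\nu_s\le22$. At that time $\int J\,d\nu_s\le C$, by the Cauchy-Schwarz inequality. Integrating \eqref{boxJ} from there, we find
\[
\iint_{[\theta^2,\theta]}\frac{J^3}{(1+v)^3}\le C .
\]
Finally $G\le J^2/(1+v)$. Hence, by \eqref{v6} once more,
\[
I(\theta)-I(\theta^2)=\iint_{[\theta^2,\theta]}G\le C\Big(\iint_{[\theta^2,\theta]}(1+v)^3\Big)^{1/3}\le C\theta^{1/3}.\qedhere
\]
\end{proof}

{\it Step 4.} The scalar curvature bound.

Fix $\theta\le1/22$ with $C_1\theta^{1/3}\le1/(8C_0)$. Let $\e=\e(n,\Lambda)\le\theta/2$ be a small constant, chosen below, and set $t_0=\min\{T,\e/(2N)\}$. Let
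\[
Q=\max_{M\times[0,t_0]}sR
\]
be attained at $(y_1,t_1)$. We may assume $Q\ge3$. We will show that $Q\le C\log^2Q$, which proves part (b).

\medskip
\noindent{\it Step 4.1.} A section that does not vanish near $(y_1,t_1)$.

Since $Nt_1\le\e/2$, there is an integer $k$ with
\[
s_1:=Nkt_1-N\in[\e/2,\e].
\]
Let $x$ be a center of $(y_1,t_1)$ at time $1/k$. Let $\sigma$ be the section of $N(K+kL)$ given by Proposition \ref{prpeak} at $(x,1/k)$. Rescale the flow by $Nk$ and translate the time $1/k$ to $0$. Then $t_1$ becomes $s_1$, and on $M\times[-N,s_1]$,
\[
v\le C_0,\qquad\eta=\om+s\Ric,\qquad R\ge-1,\qquad(s+N)R\le Q .
\]
The last inequality is an equality at $(y_1,s_1)$. Lemma \ref{legrad} with $\tau=1$ and the first inequality of Property 2 give
\begin{equation}\label{GQ}
G\le CQ\qquad\text{on }M\times[-1,s_1].
\end{equation}

Let $u$ solve $\Box u=0$ with $u=v$ at time $-\theta/2$. Then $v\le u\le C_0$, so $u(x,0)\ge1$. By Property 4, $|\pa u|\le C$ for $s\ge0$. By Property 3,
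\[
u(y_1,s_1)=\int u(\cdot,0)\,d\nu_{y_1,s_1;0}\ge1-C\sqrt\e .
\]
We now fix $\e$ so that the right side is at least $1/2$.

Let $(y,s)$ be any point with $s\in[0,s_1]$ and $u(y,s)\ge1/4$, and take it as the base point in Lemma \ref{legap}. Put $\tau_0=(s+\theta/2)/\theta\in[1/2,1]$ and $\tau_j=\theta^j\tau_0$. Then $I(\tau_0)\le C_0$, $I(\tau_1)=u(y,s)\ge1/4$, and
\[
I(\tau_{j+1})\ge I(\tau_j)-\frac1{8C_0}I(\tau_{j-1}),\qquad j\ge1 .
\]
By induction, $I(\tau_{j+1})\ge I(\tau_j)/2$ for all $j\ge1$. As $\theta\le1/4$, this gives $I(\tau)\ge c\sqrt\tau$ for $\tau\le\theta/2$. By \eqref{heat} and \eqref{GQ},
\[
v(y,s)\ge I(\tau)-CQ\tau\ge c\sqrt\tau-CQ\tau .
\]
Taking $\tau$ to be a small multiple of $Q^{-2}$, we get $v(y,s)\ge c/Q$. Thus
\begin{equation}\label{wA}
|w|\le A:=C\log Q\qquad\text{on }\Omega=\{u\ge1/4,\ \e/4\le s\le s_1\},
\end{equation}
and we may assume $A\ge1$.

\medskip
\noindent{\it Step 4.2.} Using $w$ as a local Ricci potential.

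On $\Omega$ we have $s\ge\e/4$, so $|\Ric|^2\le C(1+|\eta|^2)$. Apply \eqref{boch} with
\[
e^\xi=A^{-2}(2-w/A)^{-1/4}.
\]
On $\Omega$ we have $e^\xi\approx A^{-2}$, $\xi'\approx A^{-1}$ and $\xi''=4\xi'^2$. Hence $P=e^\xi|\pa w|^2$ satisfies
\[
\Box P\le-e^\xi\Big(\frac12|\eta|^2+2\xi'^2|\pa w|^4\Big)\le-cA^{-2}|\Ric|^2-cP^2+C .
\]
Recall that $\Box R=|\Ric|^2\ge R^2/n$. So for a small $\delta=\delta(n,\Lambda)$ the nonnegative function $Y=P+\delta A^{-2}(R+1)$ satisfies
\[
\Box Y\le-cY^2+C\qquad\text{on }\Omega .
\]
The function $\zeta=(u-1/4)(s-\e/4)$ vanishes on the parabolic boundary of $\Omega$, and $\zeta+|\pa\zeta|+|\Box\zeta|\le C$. At a positive maximum of $\zeta^2Y$ we therefore have
\[
0\le\Box(\zeta^2Y)\le-c\zeta^2Y^2+CY+C .
\]
Hence $\zeta^2Y\le C$ on $\Omega$. Since $\zeta(y_1,s_1)\ge\e/16$, we conclude that
\[
Q=(s_1+N)R(y_1,s_1)\le CA^2\le C\log^2Q .
\]
This proves (b). By \eqref{defq} it follows that
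\begin{equation}\label{qbound}
|q(t)|\le Ct,\qquad0\le t\le t_0 .
\end{equation}

{\it Step 5.} The Bergman kernels.

Let $k\ge k_0:=\lceil1/t_0\rceil$ and $t=1/k$. For a section $\sigma$ of $N(K+kL)$, \eqref{norm} reads
\[
|\sigma|_t^2=|\sigma|_0^2\,e^{-Nk\varphi(t)-nN}.
\]
By Property 3, every such section satisfies $|\sigma|_t^2(x)\le Ck^n\int|\sigma|_0^2dV$. The section given by Proposition \ref{prpeak} with $(a,b)=(k,1)$ satisfies $|\sigma|_t^2(x)\ge C_0^{-1}k^n\int|\sigma|_0^2dV$. Since $B_k(x)$ is the supremum of $|\sigma|_0^2(x)/\int|\sigma|_0^2dV$, this proves (c). Finally $(\varphi/s)'=-q/s^2$, so \eqref{qbound} gives
\[
\big|2k\,\varphi(1/2k)-k\,\varphi(1/k)\big|\le C .
\]
Together with (c) this proves (a), with $\phi_k=\log(B_k/B_{2k})$. \qed

\begin{proof}[Proof of Corollary \ref{cocomp}]
Rescale so that $t=1$. By the Aubin-Yau theorem there is a K\"ahler metric $\hat\om=\om(1)+\ddb\psi$ with $\hat\om^n=e^{\psi+q}\om(1)^n$, where $q=q(1)$. Since $\ddb q=\om(1)+\Ric(\om(1))-\om$, we get $\Ric(\hat\om)=\om-\hat\om$. By the maximum principle and \eqref{qbound}, $|\psi|\le C$. So $\hat\om^n\approx\om(1)^n$.

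It remains to bound $\hat V=\Vol_{\hat\om}B_{\hat\om}(x,1)$ from below. In what follows, norms and integrals refer to $\om(1)$. Let $\mu=\tr_{\om(1)}\hat\om=n+\Delta\psi$ and $\zeta=\exp(-\alpha d_{\hat\om}(x,\cdot))$. For $\alpha=\alpha(n)$ large, the Bishop-Gromov inequality gives
\[
\int\zeta^2\approx\hat V\approx\int\zeta^{2n/(n-1)}.
\]
Also $|\pa\zeta|^2\le\alpha^2\mu\zeta^2$. Put $u=\zeta e^{2\alpha^2\psi}$. Multiplying $\mu=n+\Delta\psi$ by $u^2$ and integrating by parts,
\begin{align*}
\int u^2\big(\mu+4\alpha^2|\pa\psi|^2\big)&\le\int u^2\big(n+2\alpha\sqrt\mu\,|\pa\psi|\big)\\
&\le\int u^2\Big(n+\frac\mu2+2\alpha^2|\pa\psi|^2\Big).
\end{align*}
Hence $\int|\pa u|^2\le C\int u^2$. We have $u\approx\zeta$, and $|R|\le C$ at time $1$. So the Sobolev inequality of Property 1 gives $\hat V^{(n-1)/n}\le C\hat V$.
\end{proof}

\section{Proof of Theorem \ref{thconv}, convergence}

From now on constants may also depend on $V$ and on fixed choices of $a,b,k,s$, but never on $i$. We often drop the index $i$, and we pass to subsequences without comment.

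\subsection{Preliminaries}

We need four facts.

\medskip
(1). {\it Norms of sections.} Fix $a,b$. By Theorem \ref{thmain} (b), the norms $|\cdot|_s$ on $aL+bK$ are uniformly equivalent for $s$ in a compact subset of $(0,t_0]$. By Lemma \ref{legrad} and Property 2, every holomorphic section satisfies
\[
\sup|\nb\sigma|_s\le C\sup|\sigma|_s\qquad\text{for each fixed }s\in(0,t_0].
\]
If $b=0$, then \eqref{norm} and \eqref{qbound} give $\big|\log|\sigma|_s-\log|\sigma|_0\big|\le C(n,\Lambda)|a|s$.

\medskip
(2). {\it Volumes.} By Property 1 and Theorem \ref{thmain} (b), for $t\le t_0$ a ball of radius $r\le\sqrt t$ in $(M,\om(t))$ has volume at least $cr^{2n}$.

\medskip
(3). {\it Distances.} For $t\le t_0$,
\begin{equation}\label{dist}
d_0\le d_t+C(n,\Lambda)\sqrt t .
\end{equation}
Indeed, Perelman's lower bound for the heat kernel by the reduced length \cite{P}, applied to the constant curve, gives $p(y,t;y,t/2)\ge ct^{-n}$. By Property 3, $y$ is then within $C\sqrt t$ of the center, so $\int d_{t/2}(y,\cdot)\,d\nu_{y,t;t/2}\le C\sqrt t$. Let $u$ solve the heat equation with initial value $d_0(x,\cdot)$. It is $1$-Lipschitz at all times, so $|u(y,t)-u(y,t/2)|\le C\sqrt t$ for every $y$. Summing over dyadic times gives $|u(\cdot,t)-u(\cdot,0)|\le C\sqrt t$, and \eqref{dist} follows.

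\medskip
(4). {\it Projective embeddings.} Fix $k\ge k_0$ and $t=1/k$, and let $\hat\om$ be given by Corollary \ref{cocomp}, with distance $\hat d$. The form $k\hat\om$ is the curvature of the metric $\Vert\cdot\Vert^2=|\cdot|_t^2e^{-k\psi}$ on $K+kL$. Its Ricci curvature is greater than $-1$. Its volume is bounded above, because $R\ge-\Lambda$ along the flow. Its unit balls have volume at least $c$, so its diameter is bounded too.

We can thus apply the theorem of Liu and Sz\'ekelyhidi (\cite{LS}, Theorems 1.1, 1.2 and their proofs, which follow Section 4 of \cite{DS}). It provides an integer $\ell$ with these properties. Orthonormal bases $\{\sigma_l\}$ of $H^0(\ell(K+kL))$ satisfy $\sum\Vert\sigma_l\Vert^2\approx1$, and they define embeddings $\Phi_i^{(k)}$ into a fixed projective space. The images converge as algebraic varieties to a normal projective variety $X^{(k)}$. The maps $\Phi_i^{(k)}$ converge to a homeomorphism from the Gromov-Hausdorff limit of $(M_i,\hat d)$ onto $X^{(k)}$.

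As the limit cycle is a normal variety, the convergence holds in the Hilbert scheme, by Hironaka's lemma. In particular it is smooth near regular points. We choose one subsequence that works for all $k$. We write $d_{FS}^{(k)}$ for the distance of the projective space, pulled back by $\Phi_i^{(k)}$.

\begin{lemma}\label{leequiv}
Let $k,k'\ge k_0$ and $x_i,y_i\in M_i$. Then $d_{1/k}(x_i,y_i)\to0$ if and only if $d_{FS}^{(k')}(x_i,y_i)\to0$.
\end{lemma}

\begin{proof}
Let $t=1/k$. By (1), the sections defining $\Phi_i^{(k')}$ satisfy $\sum|\sigma_l|_t^2\approx1$ and $|\nb\sigma_l|_t\le C$. So $d_{FS}^{(k')}\le Cd_t$. As this holds for all pairs $k,k'$, it is enough to prove the converse for $k'=k$. By (4), we must show that $\hat d(x_i,y_i)\to0$ implies $d_t(x_i,y_i)\to0$.

Fix a large integer $j$ and put $a=Njk$. In this proof $C,c$ do not depend on $j$. For $x\in M$ let $\sigma$ be the section of $Nj(K+kL)$ given by Proposition \ref{prpeak} at $(x,t)$. We have $\Vert\sigma\Vert^2=|\sigma|_t^2e^{-a\psi}$. By the gradient estimate under a lower Ricci bound (\cite{DS}, Proposition 2.1), $\Vert\sigma\Vert$ is Lipschitz for $\hat d$, with a constant depending on $j$ but not on $i$ or $x$. So there is $\delta_j>0$ such that $\hat d(x,y)<\delta_j$ implies
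\[
\big|\log|\sigma|_t^2(y)-a\big(\psi(y)-\psi(x)\big)\big|=\big|\log\Vert\sigma\Vert^2(y)-\log\Vert\sigma\Vert^2(x)\big|\le1 .
\]
It follows that $a(\psi(y)-\psi(x))\le1+\log C_0$. The same bound holds with $x$ and $y$ interchanged. Hence $|\sigma|_t^2\ge e^{-2}C_0^{-1}$ on the connected set $B=B_{\hat\om}(x,\delta_j)$.

By Lemma \ref{legrad}, $|\nb\sigma|_t\le C\sqrt a$. So $|\sigma|_t\ge c$ on every $d_t$-ball of radius $c/\sqrt a$ centered in $B$. By (2), each such ball contributes at least $ca^{-n}$ to $\int|\sigma|_t^2dV_t\le Ca^{-n}$. Thus at most $C$ of them can be pairwise disjoint. Since $B$ is connected, its $d_t$-diameter is at most $C/\sqrt a$. As $j$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The limit variety, its singularities and the regular set}

Set $k=k_0$, $t=1/k$, $\Phi_i=\Phi_i^{(k)}$ and $X=X^{(k)}$. We regard $M_i$ as a submanifold of $\mathbb{CP}^D$. Equicontinuity and uniform convergence of functions on $M_i$ refer to the distance of $\mathbb{CP}^D$. The argument has four steps.

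\medskip
{\it Step 1.} The Gromov-Hausdorff limits.

By Lemma \ref{leequiv}, for each $k'\ge k_0$ the functions $d_{1/k'}$ on $M_i\times M_i$ are equicontinuous. They converge to a continuous function on $X\times X$ which vanishes only on the diagonal. This is a distance inducing the topology of $X$. By \eqref{dist} the functions $d_0$ are equicontinuous as well. They converge to a continuous pseudo-distance on $X$. Let $Z$ be the associated metric space and $\pi$ the quotient map. This proves (c).

\medskip
{\it Step 2.} Local frames of $K$ and $L$.

Let $p\in X$ and $x_i\to p$. Let $\sigma_i$ and $\tilde\sigma_i$ be the sections of $N(K+kL)$ and $N(K+2kL)$ given by Proposition \ref{prpeak} at $x_i$. By (1) and Lemma \ref{leequiv}, there is a ball $O\subset\mathbb{CP}^D$ around $p$ such that $|\sigma_i|_t\approx|\tilde\sigma_i|_t\approx1$ on $M_i\cap O$ for large $i$. So
\[
e_i=\tilde\sigma_i/\sigma_i,\qquad\Omega_i=\sigma_i^2/\tilde\sigma_i
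\]
are holomorphic frames of $NkL$ and $NK$ on $M_i\cap O$, with $|e_i|_t\approx|\Omega_i|_t\approx1$.

On $NK$ the norm $|\cdot|_t$ is the one induced by $\om(t)$. Also $\om(t)\ge c\,\om_{FS}$, because $\Phi_i$ is Lipschitz. Hence
\begin{equation}\label{adapted}
|\Omega_i\wedge\bar\Omega_i|^{1/N}\approx dV_t\ge c\,\om_{FS}^n\qquad\text{on }M_i\cap O .
\end{equation}
These measures have bounded mass. So the $\Omega_i$ converge on $X_{reg}\cap O$ to a nowhere vanishing section $\Omega_\infty$ of $NK_X$ with $\int|\Omega_\infty\wedge\bar\Omega_\infty|^{1/N}<\infty$. As $X$ is normal, this says that $NK_X$ is Cartier and that $X$ is log terminal. Together with (4), this proves (a).

The function $-(Nk)^{-1}\log|e_i|_0^2$ is a potential of $\om_i$ on $M_i\cap O$. By (1) it differs from $-(Nk)^{-1}\log|e_i|_{1/k'}^2$ by at most $C/k'$. For each $k'$ the latter functions are bounded and equicontinuous, by (1) and Lemma \ref{leequiv}. So the potentials converge uniformly to a continuous function on $X\cap O$. It is plurisubharmonic on the regular part, hence everywhere. This proves (b).

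The frames also let us pass arbitrary sections to the limit.

\begin{lemma}\label{lesec}
Fix integers $a,b$. Let $\varsigma_i\in H^0(M_i,aL+bK)$ satisfy $|\varsigma_i|_t\le C$. Then a subsequence of $|\varsigma_i|_t$ converges uniformly to a continuous function $\Theta$ on $X$, whose zero set is algebraic. If the $\varsigma_i$ have no zeros and $\Theta\not\equiv0$, then $\Theta>0$.
\end{lemma}

\begin{proof}
Equicontinuity follows from (1) and Lemma \ref{leequiv}. On $M_i\cap O$ write $\varsigma_i^{Nk}=g_i\,e_i^a\,\Omega_i^{kb}$. The holomorphic functions $g_i$ are bounded, so they converge on $X_{reg}\cap O$. By normality the limit $g$ extends to $X\cap O$, and $\Theta^{Nk}\approx|g|$. So $\{\Theta=0\}$ is analytic, hence algebraic. In the last case it is a proper subvariety, and it misses $X_{reg}$ by Hurwitz's theorem. Being locally the zero set of one function on a normal variety, it is then empty.
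\end{proof}

{\it Step 3.} The set $U$.

Assume from now on that $|R|\le\Lambda$ at time $0$. Then $L^n$ and $K\cdot L^{n-1}$ are bounded. By the theorem of Koll\'ar and Matsusaka \cite{KM}, the pairs $(M_i,L_i)$ lie in a bounded family. So all the numbers $K^j\cdot L^{n-j}$ are bounded, and for a fixed $a$ the bundles $aL-K$ have nonzero sections $\varsigma_i$. Normalize them by $\sup|\varsigma_i|_0=1$. By \eqref{norm} and \eqref{qbound},
\begin{equation}\label{anti}
|\varsigma_i|_t^2\approx|\varsigma_i|_0^2\,e^{\dot\varphi(t)},\qquad\dot\varphi(t)=-\int_0^tR\,ds\le\Lambda t .
\end{equation}
So Lemma \ref{lesec} applies. We check that $\Theta\not\equiv0$.

At time $0$ we have $\Delta|\varsigma_i|_0^2\ge-(na+\Lambda)|\varsigma_i|_0^2$. Moser's iteration gives $\int|\varsigma_i|_0^2dV\ge c$. So $|\varsigma_i|_0\ge c$ on a set of volume at least $c_1>0$. On the other hand the volume of $\om(s)$ is $(2\pi)^n(L+sK)^n/n!$, a polynomial in $s$ with bounded coefficients. Therefore
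\[
\int\big(1-e^{\dot\varphi(s)-\Lambda s}\big)dV\le Cs
\]
with $C$ independent of $s$, and the integrand is nonnegative. For a small fixed $s\le t$ we get $\dot\varphi(s)\ge-1$ outside a set of volume $c_1/2$. There $\dot\varphi(t)\ge-C$, by Theorem \ref{thmain} (b). So $\sup|\varsigma_i|_t\ge c$, as required.

Thus $U=X_{reg}\cap\{\Theta>0\}$ is nonempty and Zariski open. Fix a point of $U$ and a small coordinate ball $\mathbb B$ around it. By smooth convergence, $\mathbb B$ is also a coordinate ball in $M_i$ for large $i$, on which $\om_{FS}$ is comparable to the Euclidean form $\beta$. By \eqref{anti}, $|\dot\varphi(t)|\le C$ on $\mathbb B$. With \eqref{qbound}, \eqref{adapted} and the convergence of $\Omega_i$, we obtain
\begin{equation}\label{Fbound}
|\varphi(t)|+|F|\le C\quad\text{on }\mathbb B,\qquad F:=\log(\om^n/\beta^n).
\end{equation}

{\it Step 4.} Estimates on $U$.

Here all quantities refer to $\om=\om_i$, at time $0$. We adapt two computations of Chen and Cheng \cite{CC}.

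Let $\{\sigma_l\}$ be the basis in (4). Put
\[
\gamma=\ell^{-1}\om_{FS}|_M,\qquad u=\ell^{-1}\log\sum|\sigma_l|_0^2,\qquad\mu=\tr_\om\gamma .
\]
Then $\Ric=k\om-\gamma+\ddb u$ and $\Delta u=\mu-nk+R$. By \eqref{norm}, $|u-k\varphi(t)|\le C$. So $u\le C$ on $M$ and $u\ge-C$ on $\mathbb B$.

Let $\mathcal T=\mu\om-\gamma$, viewed as a Hermitian form on covectors. It satisfies $0\le\mathcal T\le\mu\om$, and it is divergence free because $\gamma$ is closed. The bisectional curvature of $\gamma$ is bounded above, so the Chern-Lu inequality gives
\[
\Delta\log\mu\ge\frac{\langle\Ric,\gamma\rangle}\mu-C\mu\ge\Delta u-\frac{\langle\mathcal T,\ddb u\rangle}\mu-C\mu .
\]
Let $m=2n$ and $Y=\mu e^{Au}$, with $A\ge m$ a large constant. Then
\[
\Delta\log Y\ge\mu-C-\mu^{-1}\langle\mathcal T,\ddb u\rangle .
\]
Multiply by $Y^m$ and integrate over $M$. The left side gives $-m\int Y^m|\pa\log Y|^2$. Since $Y^m/\mu=Y^{m-1}e^{Au}$, the last term gives, after integration by parts,
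\begin{multline*}
\int\frac{Y^m}\mu\Big((m-1)\re\mathcal T(\pa\log Y,\pa u)+A\,\mathcal T(\pa u,\pa u)\Big)\\
\ge-\frac{(m-1)^2}{4A}\int Y^m|\pa\log Y|^2 .
\end{multline*}
Therefore $\int\mu^{m+1}e^{mAu}\le C\int\mu^me^{mAu}$. By H\"older's inequality both sides are at most $C\int e^{mAu}\le C$. Hence $\mu_0=\tr_\om\beta$ is bounded in $L^{2n}(\mathbb B)$.

On $\mathbb B$ we have $\Ric=-\ddb F$ and $\Delta F=-R$. Bochner's formula gives
\begin{multline*}
\Delta\big(e^{F/2}|\pa F|^2\big)\\
=e^{F/2}\Big(|\Ric|^2+\big|F_{jk}+\tfrac12F_jF_k\big|^2-\tfrac12R|\pa F|^2-2\re\langle\pa R,\pa F\rangle\Big).
\end{multline*}
Also $\Delta\log\mu_0\ge-|\Ric|$, and $\mu_0\ge c$ by \eqref{Fbound}. Set $P=e^{F/2}|\pa F|^2+\log(\mu_0/c)+1$. Writing the term containing $\pa R$ as a divergence plus lower order terms, we get
\[
\Delta P\ge-CP+\operatorname{div}\Xi,\qquad|\Xi|\le C|\pa F|\le CP .
\]
Let $\zeta$ be a cut-off function in $\mathbb B$. Testing with $\zeta^2P^{2r-1}$, $r\ge1$, yields
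\[
\int|\pa(\zeta P^r)|^2\le Cr^2\int\big(\zeta^2+\mu_0|\pa\zeta|_\beta^2\big)P^{2r}.
\]
Since $\mu_0$ is bounded in $L^{2n}$ and $\frac{2n}{2n-1}<\frac n{n-1}$, Moser's iteration applies with the Sobolev inequality \eqref{hyp}. With the usual interpolation, it bounds $P$ locally by its local $L^1$ norm. That norm is bounded, as one sees by testing $\Delta F=-R$ with $\zeta^2F$. So on a smaller ball $\mu_0+|\pa F|\le C$, and $\om\approx\beta$ by \eqref{Fbound}.

The bounded potential $\phi$ of Step 2 now solves $\det(\phi_{j\bar k})=e^F$, with $\ddb\phi$ bounded and $F$ Lipschitz. By the interior estimate of Yu Wang \cite{Wa}, $\phi$ is locally bounded in $C^{2,\alpha}$. Then $\Delta F=-R$ bounds $F$ in $C^{1,\alpha}$, and Schauder estimates bound $\phi$ in $C^{3,\alpha}$, for every $\alpha<1$. If $R$ is constant, the two equations bootstrap to bounds on all derivatives. This gives the convergence in (d).

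Finally, since $\om_i\approx\beta$, the coordinate ball contains a $d_0$-ball of definite radius about its center. So the center is the only point of its fiber under $\pi$, and $\pi$ is open and isometric near it. The set $\pi(U)$ is dense because $U$ is dense in $X$. This completes the proof of Theorem \ref{thconv}. \qed

\begin{proof}[Proof of Corollary \ref{coprop}]
We have $-(n+1)\le\lambda\le\Lambda$. So if the statement fails, it fails along a sequence with $\lambda$ fixed. Steps 1 and 2 apply to this sequence. Let $\varsigma_i$ be a nowhere vanishing section of $K-\lambda L$ with $\sup|\varsigma_i|_t=1$. By Lemma \ref{lesec}, $|\varsigma_i|_t\ge c$. Given $x\in M_i$, let $\sigma$ be the section of $N(K+k_0L)$ from Proposition \ref{prpeak}. Then $\sigma\varsigma_i^{-N}$ is a section of $N(k_0+\lambda)L$. Its norm $|\cdot|_t$ is at most $C$ on $M_i$ and at least $1$ at $x$. By (1) this norm is comparable to $|\cdot|_0$. As the volume is bounded, the Bergman kernel at $x$ is at least $c$, a contradiction.
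\end{proof}

\section{Remark}

We close by stating what has not been proved.

For a general polarization we obtain the partial $C^0$ estimate in the adjoint form of Theorem \ref{thmain} (a). We do not know whether the Bergman kernel of a power of $L$ alone has a uniform lower bound.

We do not claim that $\pi$ is injective outside $U$, and we do not expect this in general. The variety $X$ is $\mathbb Q$-Gorenstein, and it is polarized by the limit of $K+kL$ rather than that of $L$. It should be thought of as a partial resolution of $Z$, produced instantly by the flow.

As for the conjecture in \cite{TV}, Theorem \ref{thconv} (d) places the singular set inside the image of a proper subvariety. It does not show that the two coincide, and the codimension of the singular set is not addressed here.

\begin{thebibliography}{TZZZZ}

\bibitem[Ba0]{Ba0} R. Bamler, {\it Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018).

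\bibitem[Ba1]{Ba1} R. Bamler, {\it Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[Ba2]{Ba2} R. Bamler, {\it Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023).

\bibitem[Ba3]{Ba3} R. Bamler, {\it Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[Be]{Be} R. Berman, {\it Relative K\"ahler-Ricci flows and their quantization}, Anal. PDE 6 (2013).

\bibitem[CC]{CC} X. X. Chen and J. Cheng, {\it On the constant scalar curvature K\"ahler metrics (I): a priori estimates}, J. Amer. Math. Soc. 34 (2021).

\bibitem[CW]{CW} X. X. Chen and B. Wang, {\it Space of Ricci flows (II), Part B: weak compactness of the flows}, J. Differential Geom. 116 (2020).

\bibitem[CWe]{CWe} X. X. Chen and B. Weber, {\it Moduli spaces of critical Riemannian metrics with $L^{n/2}$ norm curvature bounds}, Adv. Math. 226 (2011).

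\bibitem[DS]{DS} S. Donaldson and S. Sun, {\it Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).

\bibitem[Ha]{Ha} M. Hallgren, {\it K\"ahler-Ricci tangent flows are infinitesimally algebraic}, arXiv preprint, 2023.

\bibitem[HZ]{HZ} M. Hallgren and J. Zhang, {\it Singular K\"ahler-Ricci shrinkers and polarized Fano fibrations}, arXiv:2605.25213.

\bibitem[JS]{JS} W. Jian and J. Song, {\it Type I estimates for the K\"ahler-Ricci flow I}, arXiv:2609.39620.

\bibitem[JST]{JST} W. Jian, J. Song and G. Tian, {\it Finite time singularities of the K\"ahler-Ricci flow}, arXiv:2310.07945.

\bibitem[Ji]{Ji} W. Jiang, {\it Bergman kernel along the K\"ahler-Ricci flow and Tian's conjecture}, J. Reine Angew. Math. 717 (2016).

\bibitem[KM]{KM} J. Koll\'ar and T. Matsusaka, {\it Riemann-Roch type inequalities}, Amer. J. Math. 105 (1983).

\bibitem[LT]{LT} G. La Nave and G. Tian, {\it A continuity method to construct canonical metrics}, Math. Ann. 365 (2016).

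\bibitem[LS]{LS} G. Liu and G. Sz\'ekelyhidi, {\it Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal. 32 (2022).

\bibitem[P]{P} G. Perelman, {\it The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[ST]{ST} N. Sesum and G. Tian, {\it Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst. Math. Jussieu 7 (2008).

\bibitem[Ti1]{Ti1} G. Tian, {\it K\"ahler-Einstein metrics on algebraic manifolds}, Proceedings of the ICM, Kyoto, 1990.

\bibitem[Ti2]{Ti2} G. Tian, {\it K\"ahler-Einstein metrics with positive scalar curvature}, Invent. Math. 130 (1997).

\bibitem[TV]{TV} G. Tian and J. Viaclovsky, {\it Moduli spaces of critical Riemannian metrics in dimension four}, Adv. Math. 196 (2005).

\bibitem[TZZZZ]{TZZZZ} G. Tian, Q. S. Zhang, Z. L. Zhang, M. Zhu and X. H. Zhu, {\it Laplace comparison on K\"ahler Ricci flow and convergence}, arXiv:2509.14820.

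\bibitem[TZz]{TZz} G. Tian and Z. L. Zhang, {\it Regularity of K\"ahler-Ricci flows on Fano manifolds}, Acta Math. 216 (2016).

\bibitem[TZo]{TZo} G. Tian and Zhou Zhang, {\it On the K\"ahler-Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B 27 (2006).

\bibitem[WZ]{WZ} F. Wang and X. H. Zhu, {\it Tian's partial $C^0$-estimate implies Hamilton-Tian's conjecture}, Adv. Math. 381 (2021).

\bibitem[Wa]{Wa} Y. Wang, {\it On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations}, Math. Res. Lett. 19 (2012).

\bibitem[Ye]{Ye} R. Ye, {\it The logarithmic Sobolev and Sobolev inequalities along the Ricci flow}, Commun. Math. Stat. 3 (2015).

\bibitem[ZZ]{ZZ} J. Zhang and K. Zhou, {\it On the geometry of non-collapsed polarized cscK surfaces}, arXiv:2606.02816.

\bibitem[Zk]{Zk} K. Zhang, {\it Some refinements of the partial $C^0$ estimate}, Anal. PDE 14 (2021).

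\bibitem[Zq]{Zq} Q. S. Zhang, {\it A uniform Sobolev inequality under Ricci flow}, Int. Math. Res. Not. (2007), with erratum.

\end{thebibliography}

\end{document}
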